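# Volume and topology in Hilbert geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study quotients of properly convex domains of $\mathbb{RP}^n$ that have finite Hilbert volume. We show that every such quotient is the interior of a compact orbifold with boundary, so that its fundamental group is finitely presented. When the domain is indecomposable, we also bound the number of generators of the group and, for manifolds, the sum of the Betti numbers by a dimensional constant times the volume. No strict convexity or boundary regularity is assumed.

## Introduction

One of the main facts about nonpositively curved manifolds is that volume controls topology. Its general form is due to Ballmann, Gromov and Schroeder [BGS]:

**Theorem 1.** *A complete real-analytic Riemannian $n$-manifold of finite volume with curvature in $[-1,0]$ is the interior of a compact manifold with boundary. If its universal cover has no Euclidean factor, the sum of its Betti numbers is at most $c(n)$ times its volume.*

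Both conclusions fail for smooth metrics, by examples of Gromov. The purpose of this work is to prove both of them in Hilbert geometry, where the metric is in general neither smooth nor nonpositively curved.

Let us first fix the setting. Let $C\subset V=\mathbb R^{n+1}$ be a closed convex cone with nonempty interior that contains no line. Write $x\le y$ when $y-x\in C$, and put $\beta(x,y)=\inf\{t: x\le ty\}$. The *properly convex domain* $\Omega=\mathbb P(\operatorname{int}C)$ carries the Hilbert distance
$$d(x,y)=\tfrac12\log\big(\beta(x,y)\beta(y,x)\big).$$
We use the same letter for a vector of $\operatorname{int}C$ and for its class. The *Hilbert volume* $\operatorname{Vol}$ is the Hausdorff measure of $d$. Both are invariant under
$$\operatorname{Aut}(\Omega)=\{g\in \mathrm{GL}(V): gC=C,\ |\det g|=1\},$$
which acts properly on $\Omega$. The domain is *indecomposable* if $C$ is not a direct sum of two nonzero cones.

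In dimension two, the link between volume and topology comes from ideal triangles. Colbois, Vernicos and Verovic [CVV] proved that each of them has area at least $\pi^3/24$. This bounds the Euler characteristic of a closed convex projective surface by its area (see [AC]). Marquis [Ma] used it to show that surfaces of finite area have finite type.

In higher dimension this approach is unavailable, since ideal simplices can have arbitrarily small volume. Finiteness of the topology was obtained for strictly convex domains by Cooper, Long and Tillmann [CLT], and by Crampon and Marquis [CM2] for strictly convex domains with $C^1$ boundary. In those cases the thin part consists of disjoint tubes and cusps. This description fails for general domains, many of which have quotients of finite volume (see for instance [BM]). To our knowledge, even finite generation of the group was not known in general.

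Our first result removes all assumptions on the domain.

**Theorem 2.** *Let $\Gamma$ be a discrete subgroup of $\operatorname{Aut}(\Omega)$ with $\operatorname{Vol}(\Omega/\Gamma)<\infty$. Then $\Omega/\Gamma$ is diffeomorphic to the interior of a compact orbifold with boundary, and $\Gamma$ is finitely presented.*

The second result is quantitative, and applies to compact quotients as well.

**Theorem 3.** *There is a constant $c=c(n)$ with the following property. Let $\Gamma$ be as in Theorem 2. Assume that $\Omega$ is indecomposable, or that $\Gamma$ has no nontrivial abelian normal subgroup. Then:*

1. *$\operatorname{Vol}(\Omega/\Gamma)\ge 1/c$, and $\Gamma$ is generated by at most $c\operatorname{Vol}(\Omega/\Gamma)$ elements.*
2. *If $\Gamma$ is torsion-free, then for every field $\mathbb F$,*
$$\sum_{i=0}^n\dim H_i(\Omega/\Gamma;\mathbb F)\le c\operatorname{Vol}(\Omega/\Gamma).$$

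**Remark.** Some assumption is needed in Theorem 3. The cone over a disc has quotients $\Sigma\times S^1$ with $\Sigma$ of any genus at least two, and their volume tends to zero with the length of the circle.

The overall plan is that of [BGS] and of Gelander's bound on the rank of lattices [Ge]. We remove a singular set, push the rest into the thick part, and count the singular strata by means of thick points. The Riemannian tools of those proofs have to be replaced.

In Section 2, gradients of displacement functions give way to the linear vector fields $x\mapsto -zx$, with $z\in\Gamma$. Their trapped sets are identified by Bernstein's theorem, and finiteness of the volume forces these sets to be linear. This takes the place of analyticity. In Section 3, a centroid map and a degree argument replace orthogonal projection, and Theorem 2 follows. Theorem 3 is proved in Section 4. Three technical lemmas are proved in the annexes.

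## 1. Preliminaries

From now on $\Gamma$ is discrete and $\operatorname{Vol}(\Omega/\Gamma)<\infty$.

### 1.1. Elementary properties

For $x\in\operatorname{int}C$, let $\|\cdot\|_x$ be the norm with unit ball $\{v:-x\le v\le x\}$, and also the associated operator norm. For $g\in\operatorname{Aut}(\Omega)$, put
$$\delta_g(x)=d(x,gx),\qquad \sigma(g)=\max_\lambda|\operatorname{Log}\lambda|,\qquad s_g(x)=\max\{\delta_g(x),\sigma(g)\},$$
where $\lambda$ runs over the complex eigenvalues of $g$ and $\operatorname{Log}$ is the principal branch. The function $\delta_g$ is $2$-Lipschitz. For given $x$ and $r$, only finitely many $g\in\Gamma$ have $\delta_g(x)\le r$.

**Proposition 4.**

1. *An invertible linear map $P$ with $PC\subset C$ is $1$-Lipschitz on $\Omega$. If it commutes with $g$, then $\delta_g(Px)\le\delta_g(x)$ and $s_g(Px)\le s_g(x)$.*
2. *The Hilbert distance of a linear section $\Omega\cap\mathbb P(L)$ is the restriction of $d$.*
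3. *If $k\ge1$ and $k\sigma(g)<\pi$, then $g$ is a polynomial in $g^k$.*
4. *The volume of a ball of radius $r$ lies between two positive constants depending only on $n$ and $r$. Moreover, $\Omega$ carries an $\operatorname{Aut}(\Omega)$-invariant Riemannian metric that is bi-Lipschitz to $d$ and has bounded sectional curvature, with bounds depending only on $n$.*

*Proof.* The first two points follow from the formula for $d$. For the third, apply the principal $k$-th root to $g^k$.

The last point is a standard consequence of Benzécri's theorem [Be], which says that $\mathrm{PGL}(V)$ acts cocompactly on pointed properly convex domains. One may take Vinberg's metric, the Hessian of $\log\int_{C^*}e^{-\varphi(x)}d\varphi$ restricted to a level set. Its jets depend continuously on the pointed domain. ∎

In particular, an $r$-separated subset of a ball of radius $R$ has at most $c(n,r,R)$ points.

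### 1.2. Small elements

The next lemma says that $s_g(x)$ measures the distance from $g$ to the identity. It is proved in Annex A.

**Lemma 5.** *Let $0<\theta\le1/2$.*

1. *$\|g^{\pm1}\|_x\le e^{2\delta_g(x)}$.*
2. *If $\|g-1\|_x\le\theta$, then $s_g(x)\le2\theta$.*
3. *There is $\eta_0(n,\theta)>0$ such that $s_g(x)\le\eta_0$ implies $\|g-1\|_x\le\theta$.*

For $0<t\le1$, define the thick part
$$E_t=\{x\in\Omega: s_g(x)>t\text{ for all }g\in\Gamma\setminus\{1\}\}.$$
By Lemma 5(3) and discreteness, every point lies in some $E_t$.

**Corollary 6.** *A point of $E_t$ is moved a distance at most $2$ by at most $c(n,t)$ elements of $\Gamma$. For $r\le1$, an $r$-separated subset of $E_t/\Gamma$ has at most $c(n,t,r)\operatorname{Vol}(\Omega/\Gamma)$ points. In particular $E_t/\Gamma$ is relatively compact.*

*Proof.* By Lemma 5, these elements have norm at most $e^4$ and are pairwise $te^{-4}/2$ apart, in a normed space of dimension $(n+1)^2$. This bounds their number. Hence the image in $\Omega/\Gamma$ of a ball of radius $r/2$ centred in $E_t$ has volume bounded below. ∎

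We use the projective Margulis lemma ([CLT, Theorem 0.1]; see also [CM1]). There is $\mu=\mu(n)\in(0,1]$ such that the group $G(x)$ generated by
$$S(x)=\{g\in\Gamma\setminus\{1\}:\delta_g(x)\le\mu\}$$
has a nilpotent subgroup of index bounded in terms of $n$.

By Mal'cev's theorem [We, Theorem 3.6], a solvable subgroup of $\mathrm{GL}_{n+1}(\mathbb C)$ has a triangularizable subgroup of index bounded in terms of $n$. So there is an integer $m=m(n)$ such that $G(x)$ has a normal subgroup $G^0$, of index dividing $m$, which is nilpotent and triangularizable over $\mathbb C$.

We need the following consequence, also proved in Annex A.

**Lemma 7.** *For $0<\theta\le1/2$ there is $\eta(\theta)\in(0,\theta]$, depending only on $n$ and $\theta$, with the following property. If $g\in\Gamma\setminus\{1\}$ and $s_g(x)\le\eta(\theta)$, there is $u\in G(x)\setminus\{1\}$ such that:*

1. *$s_u(x)\le\theta$, and either $u=g$ or $u$ is unipotent;*
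2. *the conjugacy class of $u$ in $G(x)$ is finite;*
3. *$u$ commutes with every $z\in S(x)$ such that $\sigma(z)\le1/m$.*

Put $\varepsilon_0=\min\{\eta(\mu/2)/2,\,1/m\}$, so that $4\varepsilon_0\le\mu$. Fix $0<\varepsilon\le\varepsilon_0$ and set
$$\mathcal T=\{z\in\Gamma\setminus\{1\}:\sigma(z)\le\varepsilon\}.$$
This set is invariant under conjugation.

## 2. The singular set and its complement

### 2.1. Trapped sets are linear

For $z\in\Gamma$, put
$$W_z=\sum_{\lambda>0}C\cap\ker(z-\lambda),\qquad L_z=\operatorname{span}W_z,\qquad \Omega_z=\mathbb P(W_z\cap\operatorname{int}C).$$
Convex hulls of eigenvectors play a similar role in the flat torus theorem of Islam and Zimmer [IZ]. Three properties will be used repeatedly.

- On $\Omega_z$ we have $\delta_z\le\sigma(z)$.
- If $z\ne1$ is unipotent, then $\Omega_z=\emptyset$. Otherwise $z$ would fix a point, and its powers would be bounded by Lemma 5(1).
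- A linear map that sends $C$ into $C$ and commutes with $z$ sends $W_z$ into $W_z$, hence $L_z$ into $L_z$.

The map $e^{tz}$ sends $C$ into $C$ for $t\ge0$. The backward flow detects $W_z$.

**Lemma 8.** *A vector $x$ belongs to $W_z$ if and only if $e^{-tz}x\in C$ for all $t\ge0$.*

*Proof.* The condition is clearly necessary. Assume that it holds, and let $\varphi$ belong to the dual cone $C^*$. The function $f(t)=\varphi(e^{-tz}x)$ satisfies
$$(-1)^kf^{(k)}(t)=\varphi(z^ke^{-tz}x)\ge0\qquad(k\ge0).$$
By Bernstein's theorem on completely monotone functions, $f(t)=\int e^{-\lambda t}d\nu(\lambda)$ for a positive measure $\nu$ on $[0,\infty)$.

Let $\chi$ be the characteristic polynomial of $z$. Then $\chi(-d/dt)^2f=0$, so $\int\chi(\lambda)^2e^{-\lambda t}d\nu=0$. Hence $\nu$ is carried by the positive eigenvalues of $z$.

Since $C^*$ spans $V^*$, we obtain $e^{-tz}x=\sum_{\lambda>0}e^{-\lambda t}x_\lambda$, with $\varphi(x_\lambda)\ge0$ for all $\varphi\in C^*$. Thus $x_\lambda\in C$, and differentiation gives $zx_\lambda=\lambda x_\lambda$. ∎

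For a general discrete group, $\Omega_z$ need not be a linear section. Finite volume forces it to be one.

**Proposition 9.** *If $z\in\mathcal T$ and $\Omega_z\ne\emptyset$, then $W_z=C\cap L_z$.*

*Proof.* Write $W=W_z$ and $K=C\cap L_z$. Choose $x$ in the relative interior of $W$, and put $x_t=e^{-tz}x$. These vectors lie in the relative interior of $W$, hence in $\operatorname{int}C$, and $z\in S(x_t)$.

*Step 1: recurrence.* Choose $\theta\le1/2$ with $x\in E_\theta$. Suppose that $s_g(x_t)\le\eta(\theta)$ for some $g\neq1$ and $t\ge0$. Lemma 7 gives $u\ne1$ commuting with $z$, with $s_u(x_t)\le\theta$. By Proposition 4(1), $s_u(x)\le\theta$, a contradiction. So $x_t\in E_{\eta(\theta)}$ for all $t\ge0$.

By Corollary 6, there are $t_i\to\infty$ and $\gamma_i\in\Gamma$ such that $\gamma_ix_{t_i}$ converges to some $y\in\Omega$. The elements $\gamma_iz\gamma_i^{-1}$ have bounded displacement at $y$, so they take finitely many values. After extracting a subsequence and replacing $\gamma_i$ by $\gamma_1^{-1}\gamma_i$, we may assume that the $\gamma_i$ commute with $z$. They then preserve $W$ and $K$.

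*Step 2: a monotone ratio.* On the relative interior of $W$, define
$$\psi(w)=\frac{|K\cap(w-K)|}{|W\cap(w-W)|},$$
where $|\cdot|$ is a Lebesgue measure on $L_z$. This function is continuous, homogeneous of degree zero, and invariant under the $\gamma_i$.

For $t\ge0$ we have $e^{tz}W=W$ and $e^{tz}K\subset K$. Hence $\psi(e^{tz}w)\ge\psi(w)$. If equality holds, the order intervals from $0$ to $e^{tz}w$ for the cones $K$ and $e^{tz}K$ coincide. Looking near $0$, we then get $e^{tz}K=K$.

Thus $\psi(x_t)$ decreases to a finite limit. The point $y$ is interior to $K$. It is also interior to $W$, since otherwise the denominator would tend to zero along $\gamma_ix_{t_i}$ while the numerator would not. As $\gamma_ix_{t_i+1}\to e^{-z}y$, we obtain $\psi(e^{-z}y)=\psi(y)$, and so $e^zK=K$.

It follows that $e^{-tz}K\subset C$ for all $t\geq0$. Lemma 8 gives $K\subset W$. ∎

### 2.2. Pushing each stratum into its thick part

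Let $\mathcal F$ consist of $\Omega$ and all nonempty intersections of sets $\Omega_z$ with $z\in\mathcal T$. It is a $\Gamma$-invariant family of linear sections. It is locally finite, because $\delta_z\le\varepsilon$ on $\Omega_z$.

For $F\in\mathcal F$, let $H_F$ be its stabilizer in $\Gamma$. By local finiteness, the map $F/H_F\to\Omega/\Gamma$ is proper. Define
$$\mathcal T_F=\{z\in\mathcal T:F\subset\Omega_z\},\qquad F^\circ=F\setminus\bigcup_{z\in\mathcal T\setminus\mathcal T_F}\Omega_z,$$
$$F^+=\{x\in F:\delta_z(x)>2\varepsilon\text{ for all }z\in\mathcal T\setminus\mathcal T_F\}.$$
The set $\mathcal T_F$ is finite, is contained in $S(x)$ for every $x\in F$, and satisfies $F=\bigcap_{z\in\mathcal T_F}\Omega_z$. The *strata* $F^\circ$ are nonempty and partition $\Omega$. The set $F^+$ is open in $F$, and since $\delta_z$ is $2$-Lipschitz,
$$d(x,x')>\varepsilon/2\qquad\text{for all }x\in F^+,\ x'\in F\setminus F^\circ.\tag{1}$$

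**Proposition 10.** *Each $F\in\mathcal F$ carries a smooth $H_F$-invariant vector field whose flow exists for all positive times, sends $F^\circ$ into $F^\circ$ and $F^+$ into $F^+$, and takes every point of $F^\circ$ into $F^+$ in finite time.*

*Proof.* Call a linear map *positive* if it is a combination of elements of $\Gamma$ with nonnegative coefficients. For $x\in F$, put
$$R(x)=\{z\in\mathcal T\setminus\mathcal T_F:\delta_z(x)\le2\varepsilon\}.$$
Thus $x\in F^+$ if and only if $R(x)=\emptyset$.

*Step 1: construction.* Fix $x_0\in F$. For each $z\in R(x_0)$, Lemma 7 with $\theta=\mu/2$ gives an element $u_z$. Let $B_{x_0}$ be the sum, over $z\in R(x_0)$, of all the $G(x_0)$-conjugates of $u_z$. It is positive and commutes with $S(x_0)$. For $x$ in a neighbourhood $O_{x_0}$ of $x_0$ in $F$, we have
$$S(x)\subset S(x_0),\qquad R(x)\subset R(x_0),\qquad u_z\in S(x)\ \text{ for all }z\in R(x_0).$$

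Choose points $x_i$ and smooth functions $\chi_i\ge0$, compactly supported in $O_{x_i}$, such that the functions $\chi_i\circ h^{-1}$, $h\in H_F$, form a locally finite partition of unity on $F$. Put
$$B(x)=\sum_{i,h}\chi_i(h^{-1}x)\,hB_{x_i}h^{-1}.$$
This map is smooth, equivariant and positive. It has two further properties.

(a) For $x'$ close enough to $x$, the map $B(x')$ commutes with $S(x)$.

(b) If $z\in R(x)$, then $B(x)=\sum_u a_u(x)u+B'$, where $B'$ is positive, $a_u\ge0$ and $\sum a_u=1$. Here $u$ runs over the elements of $S(x)$ that are unipotent or equal to $z$. For fixed $z$, the coefficients are continuous.

Consider the equation
$$\dot x=-B(x)x.$$
If $x\in F\cap\Omega_z$ with $z\in\mathcal T$, then $B(x)$ commutes with $z$ and preserves $L_z$. By Proposition 9, the equation therefore defines a vector field on $F$ that is tangent to every $F\cap\Omega_z$. Its flow preserves $F^\circ$.

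*Step 2: monotonicity.* Along a trajectory and for $t_1<t_2$, we have $x(t_1)=Px(t_2)$, where $P$ is a limit of products of factors $1+\tau B(x(t))$ with $\tau>0$ and $t\in[t_1,t_2]$. This map is invertible and sends $C$ into $C$.

By (a) and Proposition 4(1), the function $\delta_g(x(t))$ is therefore nondecreasing near any time at which it is at most $\mu$. Consequently $S(x(t))$ and $R(x(t))$ can only shrink as $t$ increases, so $F^+$ is forward invariant.

For the same reason, a forward trajectory remains in one thick part $E_\tau$. The set $F\cap E_\tau$ is relatively compact modulo $H_F$, so the field is bounded on it and the trajectory exists for all positive times.

*Step 3: escape.* Suppose that $x(0)\in F^\circ$ and that the trajectory never enters $F^+$. Then some $z$ belongs to $R(x(t))$ for all $t\ge0$. Since $S(x(0))$ is finite, (b) provides an element $u$ such that
$$A(t)=\int_0^ta_u(x(\tau))\,d\tau\longrightarrow\infty.$$
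This element lies in $S(x(t))$ for arbitrarily large $t$, hence for all $t\ge0$. So $B(x(t))-a_u(x(t))u$ is positive and commutes with $u$.

It follows that $x(0)=e^{A(t)u}P_tx(t)$ with $P_tC\subset C$. Hence $e^{-A(t)u}x(0)\in C$ for all $t$, and Lemma 8 gives $x(0)\in\Omega_u$. So $u$ is not unipotent, that is, $u=z$. This contradicts $x(0)\in F^\circ$. ∎

In particular $F^+$ is nonempty, and the flow takes every compact subset of $F^\circ$ into $F^+$.

## 3. Finiteness of the topology

### 3.1. Counting the strata

For $0<t\le\varepsilon$, say that $x\in F$ is *$t$-thick in $F$* if every $g\in\Gamma\setminus\{1\}$ with $s_g(x)\le t$ belongs to $\mathcal T_F$. Points of $F^+$ are $\varepsilon$-thick in $F$.

We will associate to each such point a thick point of a larger member of $\mathcal F$. The first tool is a retraction.

**Lemma 11.** *For each $F\in\mathcal F$ there is an $(n+2)$-Lipschitz retraction $p_F:\Omega\to F$, and $p_{\gamma F}\circ\gamma=\gamma\circ p_F$ for $\gamma\in\Gamma$.*

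*Proof.* Let $K=C\cap L$ be the cone over $F$, and let $k=\dim L$. For $y\in\operatorname{int}C$, the set $I(y)=K\cap(y-C)$ is a convex body of $L$. Put
$$p_F(y)=\int_{I(y)}v\,dv.$$
Equivariance is clear. If $y\in K$, then $I(y)$ is symmetric about $y/2$, so $p_F(y)$ is proportional to $y$.

If $ay\le y'\le by$, then $aI(y)\subset I(y')\subset bI(y)$. Hence $a^{k+1}p_F(y)\le p_F(y')\le b^{k+1}p_F(y)$, which gives the Lipschitz bound. ∎

**Lemma 12.** *Let $0<t\le\varepsilon$ and $t'=\eta\big(t/(n+2)\big)$. Let $x$ be $t$-thick in $F\ne\Omega$, and let $F'\in\mathcal F$ be minimal among the members strictly containing $F$. Then there are a point $y$, which is $t'$-thick in $F'$, and an element $a\in\mathcal T$ such that*
$$p_F(y)=x,\qquad F=F'\cap\Omega_a,\qquad\delta_a(y)\le2\varepsilon.$$

*Proof.* The finite set $\mathcal A=\mathcal T_F\setminus\mathcal T_{F'}$ is nonempty. By minimality, $F=F'\cap\Omega_a$ for every $a\in\mathcal A$. Put $p=p_F$, $q=\min_{a\in\mathcal A}\delta_a$, and
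$$Y=\{y\in F':p(y)=x,\ q(y)\le2\varepsilon\}.$$
This closed set contains $x$.

*Step 1: if $y\in Y$, $g\ne1$ and $s_g(y)\le t'$, then $g\in\mathcal T_F$.* Choose $a\in\mathcal A$ with $\delta_a(y)\le2\varepsilon$. Apply Lemma 7 at $y$ with $\theta=t/(n+2)$. The resulting element $u$ commutes with $a$ and with $\mathcal T_{F'}$, so it preserves $F$.

By Lemma 11, $s_u(x)\le(n+2)\theta=t$. Hence $u\in\mathcal T_F$. In particular $u$ is not unipotent, and so $u=g$.

*Step 2: $Y$ is compact.* The function $\sigma$ is positive on the finite set $\mathcal T_F$. By Step 1, $Y$ therefore lies in some $E_\tau$.

Let $(y_i)$ be a sequence in $Y$. After extraction, one $a\in\mathcal A$ satisfies $\delta_a(y_i)\le2\varepsilon$ for all $i$, and $\gamma_iy_i$ converges for suitable $\gamma_i\in\Gamma$. As in Step 1 of Proposition 9, we may assume that the $\gamma_i$ commute with $a$ and with $\mathcal T_{F'}$. They then preserve $F$, so $\gamma_ix=p(\gamma_iy_i)$ converges. Thus the $\gamma_i$ take finitely many values, and $(y_i)$ has a convergent subsequence.

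*Step 3: some $y\in Y$ satisfies $q(y)=2\varepsilon$.* Suppose not. Work in an affine chart containing $\overline\Omega$, and let $j=\dim F$. Choose an affine subspace $\mathbb R^j\times\mathbb R$ of the span of $F'$ in which $\mathbb R^j\times\{0\}$ is the span of $F$. Take $r$ such that $Y$ lies in the open ball $B(x,r)$, and put
$$U=\{y\in\Omega\cap(\mathbb R^j\times\mathbb R):q(y)<2\varepsilon,\ d(x,y)<r\}.$$
This open set is relatively compact in $\Omega$, and $p\ne x$ on its boundary.

By homotopy invariance, the Brouwer degree at $x$ of $p$ on the slice $U\cap(\mathbb R^j\times\{\tau\})$ does not depend on $\tau$. It equals $1$ for $\tau=0$, where $p$ is the identity. It equals $0$ for large $\tau$, where the slice is empty. This is a contradiction. (For $j=0$, this is just the connectedness of a line.)

Finally, let $y$ be given by Step 3. If $g\ne1$ and $s_g(y)\le t'$, then $g\in\mathcal T_F$ by Step 1. Also $g\notin\mathcal A$, because $\delta_g(y)<2\varepsilon=q(y)$. So $g\in\mathcal T_{F'}$. ∎

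Call two pairs $(F_1,x_1)$ and $(F_2,x_2)$ *close* if some $\gamma\in\Gamma$ satisfies $\gamma F_1=F_2$ and $d(\gamma x_1,x_2)<\varepsilon$. Let $N_j(t)$ be the supremum of the sizes of families of pairwise non-close pairs $(F,x)$, where $\dim F=j$ and $x$ is $t$-thick in $F$.

**Proposition 13.** *Take $\varepsilon=\varepsilon_0$. All the numbers $N_j(t)$ are finite. If $\mathcal T_\Omega=\emptyset$, then*
$$\sum_{j=0}^nN_j(\varepsilon)\le c(n)\operatorname{Vol}(\Omega/\Gamma).$$

*Proof.* The $t$-thick points of $\Omega$ lie in some $E_\tau$, and they form exactly $E_t$ when $\mathcal T_\Omega=\emptyset$. Corollary 6 thus shows that $N_n(t)$ is finite, and at most $c(n,t)\operatorname{Vol}(\Omega/\Gamma)$ in the latter case. By downward induction on $j$, it suffices to prove
$$N_j(t)\le c(n,t)\sum_{j'>j}N_{j'}(t').\tag{2}$$

Let $(F_i,x_i)$ be a family counted by $N_j(t)$. Lemma 12 associates to it triples $(F'_i,y_i,a_i)$. For each $j'>j$, fix a maximal family counted by $N_{j'}(t')$. Every $(F'_i,y_i)$ is close to a member of one of these families.

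We bound the number of indices $i$ attached to one member $(F',y)$. After translating by elements of $\Gamma$, we have for these indices
$$F'_i=F',\qquad d(y_i,y)<\varepsilon,\qquad\delta_{a_i}(y)\le4\varepsilon\le\mu.$$

We claim that
$$\|a_i^{-1}a_k-1\|_y\le\eta(t')/2\quad\Longrightarrow\quad F_i=F_k.$$
Put $g=a_i^{-1}a_k$ and assume $g\ne1$. Lemmas 5(2) and 7 give an element $u$ with $s_u(y)\le t'$ that commutes with $a_i$. Since $y$ is $t'$-thick in $F'$, we have $u\in\mathcal T_{F'}$. So $u$ is not unipotent, and $u=g$. Thus $g$ commutes with $a_i$, and $F'\subset\Omega_g$.

Now let $v\in F_i=F'\cap\Omega_{a_i}$. Its components in the eigenspaces of $a_i$ lie in $C$. They also lie in $L_g$, because $a_i$ preserves $L_g$. By Proposition 9 they belong to $W_g$. Decomposing them under $g$, we write $v$ as a sum of common eigenvectors of $a_i$ and $g$ that lie in $C$. Hence $v\in\Omega_{a_k}$. This gives $F_i\subset F_k$, and equality follows since the dimensions agree.

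By Lemma 5(1), the $a_i^{\pm1}$ have norm at most $e^2$ at $y$. The claim and a packing argument in $\operatorname{End}(V)$ show that the $F_i$ take at most $c(n,t)$ values.

For a given value $F$, the points $x_i=p_F(y_i)$ are $\varepsilon$-separated and lie within $(n+2)\varepsilon$ of $p_F(y)$. There are at most $c(n)$ of them. This proves (2). ∎

### 3.2. Proof of Theorem 2

First take $\varepsilon=\varepsilon_0$. Every $F\in\mathcal F$ contains an $\varepsilon$-thick point, by Proposition 10. So Proposition 13 shows that $\mathcal F$ has finitely many $\Gamma$-orbits.

Each $\mathcal T_F$ is finite. Hence the elements $z\in\mathcal T$ with $\Omega_z\ne\emptyset$ form finitely many conjugacy classes. None of them is unipotent, so $\sigma$ has a positive lower bound on them.

Now choose $\varepsilon\le\varepsilon_0$ smaller than this bound. For this value, $\mathcal F=\{\Omega\}$, $\mathcal T_\Omega=\emptyset$ and $\Omega^\circ=\Omega$. Also $\Omega^+\subset E_\varepsilon$ is relatively compact modulo $\Gamma$.

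Let $\xi$ be the vector field of Proposition 10. Multiply it by a positive smooth invariant function so that its Hilbert norm is at most $1$, and let $\Phi_t$ be its flow. Choose a smooth invariant function $\chi:\Omega\to[0,1]$ that vanishes on $\Omega^+$ and equals $1$ outside a closed invariant cocompact set $Q$. Put
$$h(x)=\int_0^\infty\chi(\Phi_tx)\,dt.$$
Every compact set enters $\Omega^+$ in finite time and stays there. So $h$ is finite, smooth and invariant. Moreover
$$\xi h=-\chi,\qquad h(x)\ge d(x,Q).$$

Thus $h$ induces a proper function on $\Omega/\Gamma$ and has no critical point outside $Q$. For $b>\max_Qh$, the set $\{h\le b\}$ is a manifold with boundary on which $\Gamma$ acts cocompactly, and $\Omega$ is equivariantly diffeomorphic to its interior. This manifold is contractible, so $\Gamma$ is finitely presented. ∎

## 4. Bounds in terms of the volume

We now prove Theorem 3. Take $\varepsilon=\varepsilon_0$, and let $c$ denote constants that depend only on $n$.

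The hypothesis implies $\mathcal T_\Omega=\emptyset$. Indeed, if $z\ne1$ and $\Omega_z=\Omega$, then $C=W_z$ is decomposable. Moreover $z$ acts by a positive scalar on each indecomposable summand of $C$, and the elements of $\Gamma$ with this property form an abelian normal subgroup.

For $F\in\mathcal F$, let $N_F$ be the largest size of an $\varepsilon$-separated subset of $F^+/H_F$. Proposition 13 gives
$$\sum_{F\in\mathcal F/\Gamma}N_F\le c\operatorname{Vol}(\Omega/\Gamma).\tag{3}$$

### 4.1. The number of generators

*Proof of Theorem 3(1).* Since $N_\Omega\ge1$, the lower bound on the volume follows from (3).

We construct a connected graph with an action of $\Gamma$. Its vertices are the lifts of a maximal $\varepsilon$-separated subset of $\Omega^+/\Gamma$. Join two vertices when their distance is at most $3\varepsilon$. Since $\Omega^+\subset E_\varepsilon$, Corollary 6 bounds the valences and the orders of the vertex stabilizers by $c$.

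By Proposition 10, every component of $\Omega^\circ$ meets $\Omega^+$ in a nonempty path-connected set. By (1), such sets for different components are more than $\varepsilon$ apart. So each component contains vertices, and these vertices are connected to one another in the graph.

Call *facet* a component of $F^\circ$ with $\dim F=n-1$. Each facet meets $F^+$. By (1), points of $F^+$ in different facets are more than $\varepsilon$ apart. So (3) bounds the number of orbits of facets.

For one facet in each orbit, add an edge joining vertices in the two adjacent components of $\Omega^\circ$, together with all its translates. A generic path in $\Omega$ avoids the strata of codimension at least two, so the graph is now connected. It has at most $c\operatorname{Vol}(\Omega/\Gamma)$ orbits of vertices and edges.

A group acting on a connected graph is generated by one stabilizer for each orbit of vertices and one element for each orbit of edges. This proves the bound. ∎

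### 4.2. The Betti numbers

The thick part of a stratum may still be collapsed, in the directions moved by $\mathcal T_F$. We handle this with the following form of Gromov's Betti number estimate, explained in Annex B.

**Lemma 14.** *Let $X$ be a complete Riemannian manifold of dimension at most $n$, with sectional curvature at least $-\kappa$. Suppose that $A\subset X$ is covered by $N$ balls of radius $r$, and let $A_r$ be the open $r$-neighbourhood of $A$. Then $H_*(A;\mathbb F)\to H_*(A_r;\mathbb F)$ has rank at most $c(n,\kappa,r)N$.*

*Proof of Theorem 3(2).* The manifold $M=\Omega/\Gamma$ is the disjoint union of the submanifolds $M_F=F^\circ/H_F$, for $F\in\mathcal F/\Gamma$. The union $M_{\ge j}$ of those of dimension at least $j$ is open. Those of dimension $j$ form a closed submanifold of $M_{\ge j}$.

The Thom isomorphism and the exact sequences of the pairs $(M_{\ge j},M_{\ge j+1})$ give
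$$\dim H_*(M;\mathbb F)\le\sum_{F\in\mathcal F/\Gamma}\dim H_*(M_F;\mathbb F_F),$$
where $\mathbb F_F$ is the orientation system of the normal bundle.

This system comes from a character $H_F\to\{\pm1\}$. Let $H'$ be its kernel, or take $H'=H_F$ if $\mathbb F$ has characteristic two. Then $H_*(M_F;\mathbb F_F)$ is a direct summand of $H_*(F^\circ/H';\mathbb F)$.

Give $X=F/H'$ the Riemannian metric of Proposition 4(4), and put $A=F^+/H'$. By (1), there is $r=r(n)>0$ such that $A_r\subset F^\circ/H'$. The set $A$ is covered by $2N_F$ Hilbert balls of radius $\varepsilon$, hence by $cN_F$ Riemannian balls of radius $r$.

By Proposition 10, the map $H_*(A;\mathbb F)\to H_*(F^\circ/H';\mathbb F)$ is onto. It factors through $H_*(A_r;\mathbb F)$, so Lemma 14 gives
$$\dim H_*(M_F;\mathbb F_F)\le cN_F.$$
Summing over $F$ and using (3) completes the proof. ∎

**Remark.** Two questions are left open.

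1. Theorem 2 shows that there are finitely many ends, each a product, but it does not describe their holonomy. Such a description would have to include both the cusps of strictly convex manifolds and the ends of arithmetic quotients of symmetric cones.
2. The constants obtained here come from packing and compactness arguments. Their optimal growth with $n$ is not addressed.

## Annex A. Lemmas on small elements

*Proof of Lemma 5.* (1) Write $ax\le gx\le bx$ with $b/a=e^{2\delta_g(x)}$. The image under $g$ of the unit ball of $\|\cdot\|_x$ lies between $a$ and $b$ times that ball. It has the same volume as the ball, so $a\le1\le b$. Hence $\|g\|_x\le b\le e^{2\delta_g(x)}$, and the same applies to $g^{-1}$.

(2) We have $(1-\theta)x\le gx\le(1+\theta)x$, and all eigenvalues of $g$ lie within $\theta$ of $1$. These facts give $\delta_g(x)\le2\theta$ and $\sigma(g)\le2\theta$.

(3) Choose $k_0=k_0(n,\theta)$ with the following property: among any $k_0+1$ points in a ball of radius $e^2$ of a normed space of dimension $(n+1)^2$, two are within $e^{-2}\theta/4$ of each other.

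Assume $s_g(x)\le1/k_0$. Applying this property to $1,g,\dots,g^{k_0}$ and using (1), we find $1\le k\le k_0$ with $\|g^k-1\|_x\le\theta/4$. Since $k\sigma(g)<\pi$, we have $k\operatorname{Log}g=\operatorname{Log}g^k$, and the latter has norm at most $\theta/2$. So $\|g-1\|_x\le e^{\theta/2}-1\le\theta$. ∎

*Proof of Lemma 7.* Commutators in $G^0$ are unipotent. From the second term on, the Zariski closures of the terms of its lower central series are therefore connected, and their dimensions decrease strictly until they are trivial. So $G^0$ has nilpotency class at most $k=(n+1)^2$.

Since its index is at most $m$, the group $G^0$ is generated by words of length at most $2m$ in $S(x)$. By Lemma 5(1), these generators and their inverses have norm at most $Q=e^{4m}$.

By Lemma 5(3), we can choose $\eta\le\min\{\theta,\mu,1/m\}$ such that $s_g(x)\le\eta$ implies
$$\|g^m-1\|_x\le\tfrac12\theta\,(4Q^2)^{-k}.$$
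By Proposition 4(3), $g$ is a polynomial in $g^m\in G^0$, and $g^m\ne1$. If $g^m$ is central in $G^0$, take $u=g$.

Otherwise, start from $u_0=g^m$. As long as $u_i$ is not central in $G^0$, choose one of the generators $b$ above such that $u_{i+1}=u_ibu_i^{-1}b^{-1}\ne1$. Then
$$\|u_{i+1}-1\|_x=\|(u_ib-bu_i)u_i^{-1}b^{-1}\|_x\le4Q^2\|u_i-1\|_x.$$
After at most $k$ steps we reach a nontrivial unipotent element $u$, central in $G^0$, with $\|u-1\|_x\le\theta/2$. By Lemma 5(2), $s_u(x)\le\theta$.

In both cases $u$ commutes with $G^0$, so its conjugacy class in $G(x)$ is finite. If $z\in S(x)$ and $\sigma(z)\le1/m$, then $z$ is a polynomial in $z^m\in G^0$, so it commutes with $u$. ∎

## Annex B. Gromov's estimate

We use two results of Gromov [Gr], for which [Ch] is a detailed reference. Homology has coefficients in $\mathbb F$.

- In a complete manifold of dimension at most $n$ with sectional curvature at least $-1$, the map $H_*(B(x,\rho))\to H_*(B(x,5\rho))$ has rank at most $c(n)$ whenever $\rho\le1$.
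- In such a manifold, let $B_i^j$, $0\le j\le n+1$, be finitely many open sets with $\overline{B_i^j}\subset B_i^{j+1}$, and put $B_I^j=\bigcap_{i\in I}B_i^j$. In each degree, the rank of $H_*(\bigcup_iB_i^0)\to H_*(\bigcup_iB_i^{n+1})$ is at most the sum of the ranks of the maps $H_*(B_I^j)\to H_*(B_I^{j+1})$, taken over $j\le n$ and $1\le|I|\le n+1$.

*Proof of Lemma 14.* Rescale so that the curvature is at least $-1$. Put $\rho=10^{-n-1}\min\{r,1\}$. Let $(x_i)$ be a maximal $\rho$-separated subset of $A$, and let $B_i^j=B(x_i,10^j\rho)$. Then
$$A\subset\bigcup_iB_i^0\subset\bigcup_iB_i^{n+1}\subset A_r.$$
By the Bishop–Gromov inequality, at most $c(n,\kappa,r)N$ of the intersections $B_I^j$ are nonempty. If $B_I^j\neq\emptyset$ and $i\in I$, then
$$B_I^j\subset B(x_i,10^j\rho)\subset B(x_i,5\cdot10^j\rho)\subset B_I^{j+1}.$$
The first result bounds each term of the sum in the second by $c(n)$. ∎
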